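\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\br{\mathbb R}
\def\bc{\mathbb C}
\def\bz{\mathbb Z}
\def\bq{\mathbb Q}
\def\fr{\mathfrak}
\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\cF{\mathcal F}
\def\cX{\mathcal X}
\def\cD{\mathcal D}
\def\ve{\varepsilon}

\begin{document}

\title{The exact rate of decay of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kr\"otz and Opdam proved that Maass cusp forms decay exponentially on Siegel sets. We determine how fast cusp forms really decay. For every cusp form on a semisimple group over $\bq$ and every direction $H$ in the Weyl chamber, we prove upper and lower bounds of the form $\exp(-{\rm const}\cdot e^{\kappa t})$ along $\exp tH$, with the same explicit $\kappa$ (Theorem 1.2). We then give an upper bound with an explicit constant for all groups (Theorem 1.4), and show that it is attained by generic cusp forms on quasi-split groups (Theorem 1.6). For $SL(n,\bz)$ the optimal exponent is the minimum of Givental's phase function. For $n=3$ it is $2\pi(y_1^{2/3}+y_2^{2/3})^{3/2}$.
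\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of real points of a connected semisimple algebraic group over $\bq$ of positive $\bq$-rank, and $\Gamma$ an arithmetic subgroup. Let $K$ be a maximal compact subgroup, $\theta$ its Cartan involution and $\fr g=\fr k\oplus\fr s$ the Cartan decomposition. We use the inner product $-B(X,\theta Y)$, where $B$ is a positive multiple of the Killing form.

Let $P_0=N_0M_0A$ be any minimal parabolic $\bq$-subgroup. Here $L_0=M_0A=P_0\cap\theta P_0$, and $A$ corresponds to the maximal $\bq$-split torus of $P_0/N_0$. Let $\Sigma^+$ be the set of roots of $\fr a$ in $\fr n_0$ and $\Delta$ the set of simple roots. Put
$$\fr a^+=\{H\in\fr a-\{0\}\mid \alpha(H)\ge0\mbox{ for all }\alpha\in\Delta\}.$$
For a function $\phi$ on $\Gamma\backslash G$ and a unipotent $\bq$-subgroup $U$, put
$$\phi_U(g)=\int_{(\Gamma\cap U)\backslash U}\phi(ug)\,du,$$
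where $du$ has total mass one. A cusp form is a smooth, $K$-finite and $Z(\fr g)$-finite function of moderate growth on $\Gamma\backslash G$ such that $\phi_N=0$ for the unipotent radical $N$ of each proper parabolic $\bq$-subgroup. It is bounded, and it generates an admissible $(\fr g,K)$-module consisting of cusp forms (\cite{BJ}).

Fix a cusp form $\phi\ne0$, an element $H\in\fr a^+$, and a nonempty compact set $\omega\subset L_0$ which is the closure of its interior. The size of $\phi$ in the direction $H$ is measured by
$$M(t)=\max\{|\phi(nl(\exp tH)k)|\mid n\in N_0,\ l\in\omega,\ k\in K\}.$$

\begin{problem}
Find the true rate at which $M(t)$ tends to zero.
\end{problem}

For a Maass cusp form on $SL(2,\bz)$ with nonzero first coefficient, the answer is $e^{-2\pi y}$. In higher rank, Kr\"otz and Opdam (\cite{KO}) proved for Maass cusp forms an upper bound of the shape
\begin{equation}\label{KO}
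|\phi(nmak)|\le C\min_{\alpha\in\Delta}\exp(-c_\alpha a^\alpha)
\end{equation}
on Siegel sets. We shall see that in general this gives neither the right order nor the right constant.

We begin with the order. For $\kappa\ge0$ define a normal $\bq$-subgroup of $P_0$ by
$$U(H,\kappa)=\exp\bigoplus_{\beta\in\Sigma^+,\ \beta(H)>\kappa}\fr g_\beta ,$$
and put
$$\kappa_\phi(H)=\min\{\kappa\ge0\mid \phi_{U(H,\kappa)}\ne0\}.$$
If $\kappa<\alpha(H)$ for some $\alpha\in\Delta$, then $U(H,\kappa)$ contains the unipotent radical of a maximal parabolic $\bq$-subgroup. Hence
\begin{equation}\label{range}
\max_{\alpha\in\Delta}\alpha(H)\le\kappa_\phi(H)\le\max_{\beta\in\Sigma^+}\beta(H).
\end{equation}

\begin{theorem}
Put $\kappa=\kappa_\phi(H)$. There are constants $C_1,C_2>0$ such that
$$\exp(-C_1e^{\kappa t})\le M(t)\le\exp(-C_2e^{\kappa t})$$
for all large $t$.
\end{theorem}

For a nonempty subset $J$ of $\Delta$, define $H_J\in\fr a^+$ by $\alpha(H_J)=1$ for $\alpha\in J$ and $\alpha(H_J)=0$ for the other simple roots. Let $P_J=NL$ be the standard parabolic subgroup with $N=U(H_J,0)$ and $L=Z_G(H_J)$. Then $P_\Delta=P_0$ and $[N,N]=U(H_J,1)$. Let $\cX_J$ be the lattice of linear forms on $\fr n$ which vanish on $[\fr n,\fr n]$ and are integral on $\log(\Gamma\cap N)$. For $\xi\in\cX_J$ put
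$$\phi_\xi(g)=\int_{(\Gamma\cap N)\backslash N}\phi(ng)e^{-2\pi i\xi(\log n)}dn.$$
We call $\xi$ nondegenerate if it is nonzero on the nilradical of $P_{\{\alpha\}}$ for every $\alpha\in J$. By cuspidality, $\phi_\xi=0$ for degenerate $\xi$. We call $\phi$ generic (at $P_0$) if $\phi_\xi\neq0$ for some $\xi\in\cX_\Delta$.

\begin{corollary}
Let $H=H_\Delta$. Then $\phi$ is generic if and only if $\log M(t)\ge-Ce^t$ for some $C$ and all large $t$. If $\phi$ is not generic, then $\log M(t)\le-ce^{2t}$ for some $c>0$ and all large $t$.
\end{corollary}

\begin{proof}
The number $\kappa_\phi(H_\Delta)$ is a positive integer. It equals one if and only if $\phi_{[N_0,N_0]}=\sum_{\xi\in\cX_\Delta}\phi_\xi$ is nonzero. Apply Theorem 1.2.
\end{proof}

We turn to the constant. Let $0\ne\xi\in\cX_J$. For $g=pk$ with $p\in P_J$ and $k\in K$, let $\|\xi\|_g$ be the norm of the linear form $\xi\circ\Ad(p)$ on $\fr n$. This is a function on the Riemannian symmetric space
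$$X_L=L/(K\cap L)=N\backslash G/K .$$
Define
\begin{equation}\label{defS}
S(g,\xi)=\inf_c\ \sqrt2\int_0^\infty\|\xi\|_{c(t)}\,|c'(t)|\,dt,
\end{equation}
where $c$ runs over the piecewise smooth curves in $X_L$ which start at $NgK$ and satisfy $\|\xi\|_{c(t)}\to0$. Put
$$R_J(\phi,g)=\min\{S(g,\xi)\mid\xi\in\cX_J,\ \phi_\xi\ne0\}.$$
Fix a Siegel set
$$\fr S=\{pak\mid p\in\omega_0,\ a\in A,\ k\in K,\ a^\alpha\ge t_0\mbox{ for all }\alpha\in\Delta\},$$
where $\omega_0\subset N_0M_0$ is compact and $t_0>0$.

\begin{theorem}
There are constants $C,c,\nu>0$ such that for every $J$ and every $g=pak\in\fr S$ we have
$$|\phi(g)|\le C(1+R)^\nu e^{-2\pi R}+C\exp\Big(-c\min_{\alpha\in J}a^{2\alpha}\Big),\qquad R=R_J(\phi,g).$$
The first term is omitted if $\phi_\xi=0$ for all $\xi\in\cX_J$.
\end{theorem}

This gives one exponent for all cusp forms. For $g=pak\in\fr S$ with $y=\max_{\alpha\in\Delta}a^\alpha\ge1$, put
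$$J(g)=\{\alpha\in\Delta\mid a^\alpha\ge y^{2/3}\},\qquad R(g)=\min\{S(g,\xi)\mid\xi\in\cX_{J(g)}\mbox{ nondegenerate}\}.$$

\begin{corollary}
The ratio $R(g)/y$ lies between two positive constants, and every cusp form satisfies
$$|\phi(g)|\le Cy^\nu e^{-2\pi R(g)},$$
with $C$ and $\nu$ depending on $\phi$.
\end{corollary}

\begin{proof}
By Lemma 4.1, $S(g,\xi)$ is comparable to $\|\xi\|_g$. Take $\alpha\in\Delta$ with $a^\alpha=y$, and fix a basis of the nilradical of $P_{\{\alpha\}}$ contained in $\log\Gamma$. A nondegenerate $\xi$ satisfies $|\xi(Y)|\ge1$ for some $Y$ in this basis, and $|\Ad(pa)^{-1}Y|\le C/y$. Hence $R(g)\ge cy$.

Conversely, fix a nondegenerate $\xi_0\in\cX_\Delta$. Its restriction to $\fr n$ is nondegenerate, and has norm at most $Cy$ at $g$. Hence $R(g)\le Cy$. The second term in Theorem 1.4 is $O(\exp(-cy^{4/3}))$, so it is negligible.
\end{proof}

The constant $2\pi S$ cannot be improved.

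\begin{theorem}
Suppose that $P_0$ is also a minimal parabolic subgroup over $\br$, as is the case for quasi-split groups over number fields, and that $\phi$ is generic. Put
$$\kappa=\max_{\alpha\in\Delta}\alpha(H),\qquad J=\{\alpha\in\Delta\mid\alpha(H)=\kappa\},\qquad P_J=NL .$$

{\rm (i)} For every $l\in\omega$ and every $\xi\in\cX_\Delta$ with $\phi_\xi\ne0$, we have
$$\liminf_{t\to\infty}e^{-\kappa t}\log M(t)\ge-2\pi S(l,\xi|_{\fr n}).$$

{\rm (ii)} If $H=H_\Delta$, then
$$\lim_{t\to\infty}e^{-t}\log M(t)=-2\pi\min_{l\in\omega}R_\Delta(\phi,l).$$
\end{theorem}

For $G=SL(n,\br)$ and $\Gamma=SL(n,\bz)$ everything is explicit. Write $a={\rm diag}(e^{t_1},\ldots,e^{t_n})$ and $y_j=a^{\alpha_j}=e^{t_j-t_{j+1}}$. Put $T_{n,i}=2t_i$, and define
\begin{equation}\label{Giv}
\cF(y)=\frac12\min\sum_{1\le i\le k\le n-1}\big(e^{T_{k+1,i}-T_{k,i}}+e^{T_{k,i}-T_{k+1,i+1}}\big),
\end{equation}
the minimum being taken over the real variables $T_{k,i}$ with $k<n$. This function is increasing in each $y_j$. We extend it to $[0,\infty)^{n-1}$ by decreasing limits. Let $y_J$ be obtained from $y$ by replacing $y_j$ by $0$ whenever $\alpha_j\notin J$.

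\begin{corollary}
Let $\phi$ be a Hecke--Maass cusp form for $SL(n,\bz)$, and let $\kappa$ and $J$ be as in Theorem 1.6. If $H$ is regular, then
$$\lim_{t\to\infty}e^{-\kappa t}\log M(t)=-2\pi\min_{\omega}\cF(y_J).$$
The same holds for singular $H$, provided that the $y_j$ with $\alpha_j(H)=0$ are large enough on $\omega$ in terms of the ratios of the coordinates in $J$.
\end{corollary}

\begin{proof}
The first Whittaker coefficient of $\phi$ is nonzero (\cite{Go} Section 9.3). So the lower bound follows from Theorem 1.6 (i), Lemma 5.1 and Lemma 6.1.

For the upper bound we apply Theorem 1.4 at $g=nl\exp tH$, with $n$ in a compact set. Let $\xi\in\cX_J$ be nondegenerate. If $\xi$ is supported on the simple root spaces, then its entries are nonzero integers, and Lemma 5.1 gives $S(g,\xi)\ge e^{\kappa t}\cF(y_J)$.

Otherwise take a root $\beta$ of maximal height in the support of $\xi$. It involves one simple root in $J$ and at least one outside $J$. Since $\xi(\Ad(n)E_\beta)=\xi(E_\beta)$ is a nonzero integer for the elementary matrix $E_\beta$, we get
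$$\|\xi\|_g\ge e^{\kappa t}\,T\min_{\alpha_j\in J}y_j,\qquad T=\min_{\alpha_j\notin J}y_je^{t\alpha_j(H)},$$
as soon as $T\ge1$. For large $T$, Lemma 4.1 (i) again gives $S(g,\xi)\ge e^{\kappa t}\cF(y_J)$.
\end{proof}

\begin{example}
(i) For $SL(3,\bz)$ we have
$$\cF(y_1,y_2)=(y_1^{2/3}+y_2^{2/3})^{3/2}.$$
For general $n$ and $y_j=\sqrt{j(n-j)}$ we have $\cF(y)=n(n^2-1)/6$. Both formulas are checked in Section 6.

Corollary 1.7 for maximal parabolic subgroups shows that $c_\alpha\le2\pi$ in any bound of the form \eqref{KO} for $SL(n,\bz)$. So in the direction just considered, \eqref{KO} gives an exponent of size at most $\pi n$, while the true one is about $\pi n^3/3$.

(ii) Let $\Gamma=Sp(4,\bz)$ and $H=H_\Delta$. A generic cusp form has $\kappa_\phi(H)=1$. A holomorphic Siegel cusp form has only positive definite indices in its Fourier expansion. So its constant term along the highest root group vanishes, and $\kappa_\phi(H)=3$. Thus both ends of \eqref{range} can occur.
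\end{example}

\begin{remark}
Theorem 1.2 determines the order of decay in all cases. The constant is determined only in Theorem 1.6 (ii) and Corollary 1.7. For non-generic forms, and when $P_0$ is not minimal over $\br$, we do not obtain its exact value.
\end{remark}

We now describe the earlier work. Rapid decay, faster than any power, is classical; see \cite{BJ}, and \cite{MS} for refinements. The bound \eqref{KO} was derived in \cite{KO}, following an idea of Bernstein, from the holomorphic extension of $\phi$ to the Akhiezer--Gindikin domain (\cite{AG}, \cite{KS}). For spherical cusp forms on $GL(n)$, Blomer, Harcos and Maga (\cite{BHM}) proved exponential upper bounds which are uniform in the spectral parameter. Our constants $C$ and $\nu$ are not uniform in this sense.

The function in \eqref{Giv} is the phase of Givental's integral for the Toda lattice (\cite{Gi}). Its occurrence for spherical Whittaker functions of $GL(n)$ is therefore to be expected. As far as we know, lower bounds for general cusp forms and exact exponents for general groups have not been obtained before.

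The main point in Theorem 1.2 is that a function invariant under $U(H,\kappa)$ extends further than a general one. The Akhiezer--Gindikin domain gives a strip whose width is governed by the highest root. For such a function only the roots with $\beta(H)\le\kappa$ matter. The resulting strip is wide enough to forbid faster decay. We obtain it by complex scaling, which Mazzeo and Vasy (\cite{MV}) applied to symmetric spaces, together with estimates of Nelson's type (\cite{N}). Polynomial growth at the boundary of the Akhiezer--Gindikin domain itself was studied in \cite{KO} and \cite{Si}. Theorem 1.4 uses Agmon's weighted estimates (\cite{Ag}). Theorem 1.6 uses the series expansions of Whittaker functions (compare \cite{GW}, \cite{Ha}), for which we prove a sharp majorant.

Section 2 contains the holomorphic extension. Theorems 1.2, 1.4 and 1.6 are proved in Sections 3, 4 and 5. The appendix, Section 6, identifies \eqref{defS} with \eqref{Giv}. The letters $C$, $c$ and $\nu$ denote positive constants which may change from line to line.

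\section{Holomorphic extension of constant terms}

Elements of $\fr g$ act as left-invariant vector fields. Let $\Omega$ be the Casimir operator. The span of $\phi$ under $K$ and $\Omega$ is finite-dimensional. Take a basis which is orthonormal for a $K$-invariant inner product, and regard it as a function $\Phi:G\to\bc^d$. Then
\begin{equation}\label{sol}
\Phi(gk)=\varrho(k)\Phi(g),\qquad\Omega\Phi=C_\Omega\Phi,
\end{equation}
with unitary matrices $\varrho(k)$ and a constant matrix $C_\Omega$. We call any bounded smooth function satisfying \eqref{sol} a {\it solution}. Solutions are real analytic by ellipticity. The functions $\Phi_U$ and $\Phi_\xi$ are solutions bounded by $\sup|\Phi|$, and $\phi$ is a fixed linear combination of the components of $\Phi$.

Let $P_J=NL$. Take orthonormal bases $\{Y_i\}$ of $\fr l\cap\fr s$, $\{T_i\}$ of $\fr l\cap\fr k$, and $\{E_j\}$ of $\fr n$, the $E_j$ being root vectors. Then
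$$\Omega=\sum Y_i^2-\sum T_i^2+Z+2\sum E_j^2-2\sum E_j(E_j+\theta E_j),\qquad Z=\sum[E_j,\theta E_j].$$
We have $Z\in\fr l\cap\fr s$ and $B(Y,Z)=-{\rm tr}(\ad Y|_{\fr n})$ for $Y\in\fr l$. So $Z$ is fixed by $\Ad(L)$. Elements of $\fr k$ act on a solution by constant matrices. Hence every solution $\Psi$ satisfies
\begin{equation}\label{eq}
\Big(\sum Y_i^2+Z+2\sum E_j^2+\sum B_jE_j+B_0\Big)\Psi=0
\end{equation}
with constant matrices $B_j$. After a change of $B_0$ we may add $\sum T_i^2$ to this operator. It then becomes elliptic on $P_J$.

Let $Q$ be a Lie group and $X_1,\ldots,X_m$ a basis of its Lie algebra. Fix a right Haar measure $dx$ and a compact neighborhood $Q_1$ of the identity. Put
$$\|u\|=\sup_{q\in Q}\Big(\int_{Q_1}|u(qx)|^2dx\Big)^{1/2}.$$
Another choice of $Q_1$ gives an equivalent norm. Write $X_I$ for a product of $|I|$ basis elements in any order.

\begin{lemma}
Let $\cD=\sum c_jX_j^2+\sum B_jX_j+B_0$, where the $c_j$ are scalars, the $B_j$ are matrices, and all of them are bounded by $C_0$. Suppose that $\re c_j\ge\ve$ for all $j$, where $0<\ve\le1$. If $u$ is smooth, $\cD u=0$ and $\|u\|<\infty$, then for $|I|\le n$ we have
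$$\|X_Iu\|\le(C/\ve)^nn!\,\|u\|,\qquad\sup|X_Iu|\le(C/\ve)^{n+m}(n+m)!\,\|u\|.$$
The constant $C$ does not depend on $\ve$, $n$ or $u$.
\end{lemma}

\begin{proof}
Suppose that $\cD w=f_0+\sum X_jf_j$, and put $b=\|w\|+\sum\|f_j\|$. Let $\zeta$ be a smooth real function with compact support which equals one on $Q_1$. Pair the equation with $\zeta^2w$, integrate by parts and take the real part. For $e^2=\sum\int\zeta^2|X_jw|^2dx$ this gives
$$\ve e^2\le Cbe+Cb^2.$$
The same holds for all left translates. Hence $\|X_jw\|\le Cb/\ve$.

Apply this to $w=X_Iu$ with $|I|\le n$. We have $\cD w=[\cD,X_I]u$. The commutator is a combination of products of length at most $n+1$, and the norms of its coefficients add up to at most $Cn$. So the numbers $a_n=\max_{|I|\le n}\|X_Iu\|$ satisfy
$$a_{n+1}\le C(n+1)\ve^{-1}a_n.$$
This proves the first estimate. The second follows from Sobolev's inequality.
\end{proof}

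\begin{proposition}
Let $\kappa>0$, and let $\Psi$ be a solution which is left invariant under $U=U(H,\kappa)$. For every $p\in P_0$, the function $t\mapsto\Psi(p\exp tH)$ extends holomorphically to the strip $|\im t|<\pi/2\kappa$, and satisfies there
$$|\Psi(p\exp tH)|\le C\cos(\kappa\,\im t)^{-\nu}.$$
\end{proposition}

\begin{proof}
Since $U$ is normal in $P_0$, we can regard $\Psi$ as a function on the group $Q=U\backslash P_0$. Take as basis $\{X_j\}$ the $Y_i$, the $T_i$, and the $\sqrt2E_j$ with $E_j\notin\fr u$. Then $[H,X_j]=\lambda_jX_j$ with
$$0\le\lambda_j\le\kappa.$$
Equation \eqref{eq} takes the form $(\sum X_j^2+\sum B_jX_j+B_0)\Psi=0$, with new matrices $B_j$. So $u(q,t)=\Psi(q\exp tH)$ satisfies
\begin{equation}\label{scaled}
\cD_tu(\cdot,t)=0,\qquad u(q,t+t')=u(q\exp t'H,t)\quad(t'\in\br),
\end{equation}
where
$$\cD_t=\sum e^{2t\lambda_j}X_j^2+\sum e^{t\lambda_j}B_jX_j+B_0.$$
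For $0\le\vartheta<\pi/2\kappa$ we have $|2\lambda_j-\kappa|\vartheta\le\kappa\vartheta$. Hence Lemma 2.1 applies to $e^{-i\kappa\vartheta}\cD_{i\vartheta}$ with $\ve=\cos\kappa\vartheta$.

Suppose that $u$ has been extended to $0\le\im t\le\vartheta$, holomorphically in $t$, so that \eqref{scaled} holds and $\|u(\cdot,i\vartheta)\|<\infty$. This is true for $\vartheta=0$. By Lemma 2.1 there is a $c>0$, independent of $\vartheta$, such that the series
$$\sum_{n\ge0}\frac{z^n}{n!}H^nu(\cdot,i\vartheta)$$
converges with all derivatives for $|z|\le c\,\ve$, and its sum has norm at most $2\|u(\cdot,i\vartheta)\|$. For real $z$ the sum is $u(\cdot,i\vartheta+z)$, by Taylor's formula. Using \eqref{scaled} to translate in $\re t$, we have extended $u$ to $\im t\le\vartheta+c\,\ve$. The identities \eqref{scaled} persist by analytic continuation.

Each such step multiplies $\delta=\pi/2-\kappa\vartheta$ by a factor at most $1-c'$, for a fixed $c'>0$. It at most doubles the norm. Hence $\|u(\cdot,i\vartheta)\|\le C\delta^{-\nu}$. The second estimate of Lemma 2.1 turns this into a pointwise bound, and by \eqref{scaled} the bound is independent of $\re t$. The lower half of the strip is treated in the same way.
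\end{proof}

The next lemma is the contour shift used in \cite{KO}.

\begin{lemma}
Let $U$ be one of the groups $U(H,\kappa)$, and let $\omega_1\subset P_0$ be compact. Then for $p\in\omega_1$, $a\in A$ and $k\in K$ we have
$$|\phi(pak)-\phi_U(pak)|\le C\exp\Big(-c\min_{\fr g_\beta\subset\fr u}a^\beta\Big).$$
\end{lemma}

\begin{proof}
Lemma 2.1 on the group $P_0$ gives $|Y^n\Phi|\le C^{n+1}n!$ on $P_0$ for all unit vectors $Y\in\fr n_0$.

Let $Y\in\fr u$ satisfy $\exp Y\in\Gamma$, let $p'\in P_0$, and put $Y'=\Ad(p'a)^{-1}Y$. The function
$$f(t)=\phi((\exp tY)p'ak)=\phi(p'a(\exp tY')k)$$
has period one. It is holomorphic and bounded by $C$ for $|\im t|\le c/|Y'|$. Estimating its Fourier coefficients, we get $|f(t)-f(0)|\le C\exp(-c/|Y'|)$ for real $t$. If $p'$ stays in a compact set, then $|Y'|\le C\max_{\fr g_\beta\subset\fr u}a^{-\beta}$.

A Malcev basis of the lattice $\Gamma\cap U$ consists of vectors $V_j\in\fr u$ with $\exp V_j\in\Gamma$ such that the products $\exp t_1V_1\cdots\exp t_mV_m$, $0\le t_j\le1$, cover $(\Gamma\cap U)\backslash U$. Apply the above estimate to one factor at a time, and average.
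\end{proof}

\section{Proof of Theorem 1.2}

We use the following theorem of Ahlfors and Heins (\cite{AH}). Let $F_0\not\equiv0$ be bounded and holomorphic for $\re s>0$. Then
$$\tau=-\limsup_{s\to+\infty}s^{-1}\log|F_0(s)|$$
is finite, and $s^{-1}\log|F_0(s)|\to-\tau$ as the real variable $s$ tends to $+\infty$ outside a set of finite logarithmic length.

\begin{lemma}
Let $\kappa>0$. Let $f$ be either $\phi_{U(H,\kappa)}$, or $\phi_\xi$ with $\xi\in\cX_\Delta$ vanishing on the Lie algebra of $U(H,\kappa)$. Suppose that $f(nlk)\ne0$, where $n\in N_0$, $k\in K$ and $l$ is an interior point of $\omega$. Put
$$F(s)=f(nl\exp(\kappa^{-1}(\log s)H)k),\qquad\tau=-\limsup_{s\to+\infty}s^{-1}\log|F(s)|.$$
Then $\tau$ is finite, and $\liminf_{t\to\infty}e^{-\kappa t}\log M(t)\ge-\tau$.
\end{lemma}

\begin{proof}
By Proposition 2.2, $F$ is holomorphic for $\re s>0$ and $|F(s)|\le C(|s|/\re s)^\nu$. Also $F(1)\neq0$. So the theorem of Ahlfors and Heins applies to $(s+1)^{-\nu}F(s+1)$. Hence $\tau$ is finite, and $s^{-1}\log|F(s)|\to-\tau$ outside a set of finite logarithmic length.

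Let $\ve>0$ be so small that $l\exp uH\in\omega$ for $0\le u\le\ve$. The function $|f|$ is bounded by an average of $|\phi|$ over a subgroup of $N_0$. Therefore
$$M(t)\ge\max\{|F(s)|\mid e^{\kappa t}\le s\le e^{\kappa(t+\ve)}\}.$$
For large $t$ this interval is not contained in the exceptional set. So the lower limit is at least $-\tau e^{\kappa\ve}$. Let $\ve\to0$.
\end{proof}

\noindent{\it Proof of Theorem 1.2}. Put $\kappa=\kappa_\phi(H)$. The function $\phi_{U(H,\kappa)}$ is real analytic and nonzero. The open set $N_0({\rm int}\,\omega)K$ meets every connected component of $G$. So this function does not vanish identically there, and Lemma 3.1 gives the lower bound.

For $\kappa'$ slightly smaller than $\kappa$, the group $U'=U(H,\kappa')$ corresponds to the roots with $\beta(H)\ge\kappa$, and $\phi_{U'}=0$. In the definition of $M(t)$ we may restrict $n$ to a compact set. So Lemma 2.3 gives $M(t)\le C\exp(-ce^{\kappa t})$ for $t\ge0$. \hfill$\square$

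\section{Proof of Theorem 1.4}

Fix $P_J=NL$ and $0\ne\xi\in\cX_J$. We regard $\|\xi\|$ and $S=S(\cdot,\xi)$ as functions on $X_L$. All constants in this section are independent of $\xi$. Note that $\log\|\xi\|$ is Lipschitz with a constant depending only on $L$.

\begin{lemma}
{\rm (i)} We have $c\|\xi\|\le S\le C\|\xi\|$ and $S(l\exp tH_J)=e^tS(l)$.

{\rm (ii)} $S$ is locally Lipschitz, and $|\nabla S|\le\sqrt2\|\xi\|$ almost everywhere.

{\rm (iii)} If $u$ is smooth and $S-u$ has a local minimum at $x$, then $|\nabla u(x)|\ge\sqrt2\|\xi\|_x$.
\end{lemma}

\begin{proof}
Along a curve $c$, the derivative of $\|\xi\|$ is bounded by $C\|\xi\||c'|$. This gives the lower bound in (i). Right multiplication by $\exp tH_J$ is an isometry of $X_L$ which multiplies $\|\xi\|$ by $e^t$. This gives the homogeneity, and the curve $l\exp(-tH_J)$ gives the upper bound. Assertion (ii) follows by joining curves.

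For (iii), let $B_r$ be the closed ball of radius $r$ around $x$. Every curve in \eqref{defS} leaves $B_r$. Hence
$$S(x)\ge\sqrt2\,r\min_{B_r}\|\xi\|+\min_{\partial B_r}S.$$
For small $r$ it follows that $u(x)-\min_{\partial B_r}u\ge\sqrt2\,r\min_{B_r}\|\xi\|$. Divide by $r$ and let $r\to0$.
\end{proof}

For $l\in L$ we have $(E_j\Phi_\xi)(l)=2\pi i\,\xi(\Ad(l)E_j)\Phi_\xi(l)$, and similarly for $E_j^2$. So \eqref{eq} becomes the following equation on $L$:
\begin{equation}\label{radial}
\Big(\sum Y_i^2+Z\Big)\Phi_\xi=\Big(8\pi^2\|\xi\|_l^2-2\pi i\sum\xi(\Ad(l)E_j)B_j-B_0\Big)\Phi_\xi.
\end{equation}

\begin{proposition}
For all $g\in G$ we have
$$|\Phi_\xi(g)|\le C(1+S(g,\xi))^\nu e^{-2\pi S(g,\xi)}.$$
\end{proposition}

\begin{proof}
Put
$$v=2\sqrt2\pi\|\xi\|,\qquad\sigma=2\pi S,\qquad W=|\Phi_\xi|^2,\qquad e=\sum|Y_i\Phi_\xi|^2.$$
These are functions on $X_L$. We have $|\nabla\sigma|\le v$ and $c_0v\le\sigma\le c_1v$. The function $W$ is bounded, and $|\nabla W|^2\le4We$. Let $\Delta_L$ be the Laplacian of $X_L$. By \eqref{radial},
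\begin{equation}\label{sub}
\tfrac12(\Delta_L+Z)W\ge e+(v^2-C_1(1+v))W
\end{equation}
for a constant $C_1$, which we take larger than $|Z|$.

The vector field $Z$ has divergence zero. Multiply \eqref{sub} by $h^2$, where $h\ge0$ is Lipschitz with compact support, and integrate by parts. Since $h|\nabla h||\nabla W|\le h^2e+|\nabla h|^2W$, we obtain
\begin{equation}\label{agmon}
\int(v^2-C_1(1+v))h^2W\le\int(|\nabla h|^2+C_1h|\nabla h|)W.
\end{equation}

Fix $x_0\in X_L$, and let $r$ be the distance from $x_0$. Put
$$\psi(\sigma)=\sigma-m\log(1+\sigma/m),\qquad h=\exp(\min(\psi(\sigma),T)-Dr),$$
where $T>0$ is arbitrary. Both $v$ and the volumes of balls grow at most at a fixed exponential rate. So we can fix $D$, independently of $x_0$ and $\xi$, such that $(1+v)^2e^{-2Dr}$ is integrable. Then \eqref{agmon} holds for this $h$ by cutting off. We have $|\nabla h|\le bh$ with
$$b=\frac{\sigma v}{m+\sigma}+D.$$
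Hence
$$\int qh^2W\le0,\qquad q=v^2-b^2-C_1(1+v+b).$$

Choose $m\ge c_1$ so large that $m/(2c_1)-D\ge3C_1+1$. Where $\sigma\ge m$, we have $v\ge1$ and $0\le b\le v-(3C_1+1)$. So $q\ge v\ge1$ there. Where $\sigma<m$, the function $v$ is bounded, so $q\ge-C$ and $h\le e^{m-Dr}$. It follows that $\int h^2W\le C$. Letting $T\to\infty$, we get
\begin{equation}\label{L2}
\int e^{2\psi(\sigma)-2Dr}W\le C,
\end{equation}
uniformly in $x_0$ and $\xi$.

By \eqref{sub} we have $(\Delta_L+Z)W\ge-CW$. So $W(x_0)$ is at most a constant times the mean of $W$ over any ball of radius at most one around $x_0$ (\cite{GT} Theorem 9.20). Take the radius $1/(1+v(x_0))$. On this ball $\sigma$ varies by a bounded amount. Now \eqref{L2} gives
$$W(x_0)\le C(1+v(x_0))^{\dim X_L}e^{-2\psi(\sigma(x_0))},$$
which proves the proposition.
\end{proof}

\noindent{\it Proof of Theorem 1.4}. Let $g=pak\in\fr S$. A root $\beta$ occurring in $[\fr n,\fr n]$ satisfies $\beta(H_J)\ge2$. So $a^\beta\ge c\min_{\alpha\in J}a^{2\alpha}$. By Lemma 2.3, $|\phi(g)-\phi_{[N,N]}(g)|$ is bounded by the second term in the theorem. Moreover
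$$\phi_{[N,N]}(g)=\sum_{\xi\in\cX_J}\phi_\xi(g).$$
The operators $\Ad(pa)^{-1}$ are uniformly bounded on $\fr n$ for $g\in\fr S$. So $S(g,\xi)\ge c|\xi|$ by Lemma 4.1 (i). Hence at most $C(1+T)^{\dim\fr n}$ elements of $\cX_J$ satisfy $S(g,\xi)\le T$. Apply Proposition 4.2 and sum over the shells $R+j\le S(g,\xi)<R+j+1$, $j=0,1,\ldots$. This gives the first term. \hfill$\square$

\section{Proof of Theorem 1.6}

In this section $P_0$ is minimal over $\br$. Then $\fr b=\fr l_0\cap\fr s$ is maximal abelian in $\fr s$, and $L_0=(\exp\fr b)(K\cap L_0)$. Let $\beta_1,\ldots,\beta_r$ be the simple roots of $\fr b$ in $\fr n_0$. They form a basis of $\fr b^*$, and their restrictions to $\fr a$ are the elements of $\Delta$.

For $x\in[0,\infty)^r$ put
\begin{equation}\label{defF}
\cF(x)=\inf_c\ \sqrt2\int_0^\infty\Big(\sum x_j^2e^{2\beta_j(c(t))}\Big)^{1/2}|c'(t)|\,dt .
\end{equation}
Here $c$ runs over the piecewise smooth curves in $\fr b$ starting at $0$ along which the sum tends to zero. The function $\cF$ is increasing and homogeneous of degree one.

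It is also upper semicontinuous. To see this, follow an almost optimal curve for $x$ until the sum is small, and then move in the direction $-H_\Delta$. The resulting curve is admissible for all $x'$, and its cost depends continuously on $x'$.

For $\xi\in\cX_\Delta$ let $\xi_j$ be its restriction to the root space of $\beta_j$.

\begin{lemma}
{\rm (i)} Let $P_J=NL$ and $\xi|_{\fr n}\ne0$. For $n\in N_0$ and $Y\in\fr b$ we have $S(n\exp Y,\xi|_{\fr n})=\cF(x)$, where $x_j=|\xi_j|e^{\beta_j(Y)}$ if $\beta_j|_{\fr a}\in J$, and $x_j=0$ otherwise.

{\rm (ii)} If $\xi$ is nondegenerate, then $\xi_j\ne0$ for all $j$.
\end{lemma}

\begin{proof}
(i) Since $\xi$ is fixed by $N_0$, the norm of $\xi|_{\fr n}$ at $n\exp Y$ equals $|x|$. The Iwasawa projection $X_L\to\fr b$ does not increase lengths, and it is an isometry on each flat $n\exp\fr b$. So the infima \eqref{defS} and \eqref{defF} agree.

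(ii) Consider the proper complex parabolic subgroups containing $P_0$ on whose nilradicals $\xi$ vanishes. If some $\xi_j=0$, this finite set is nonempty. It is stable under the Galois group, because $\xi$ is rational. The intersection of its members is thus a proper parabolic $\bq$-subgroup. Its nilradical is the sum of their nilradicals, so $\xi$ is degenerate.
\end{proof}

Fix a nondegenerate $\xi\in\cX_\Delta$, and write $S(Y)=S(\exp Y,\xi)$.

\begin{proposition}
The function $\Phi_\xi(\exp Y)$ extends holomorphically to $\fr b_\bc$. For every $\lambda>2\pi$ there is a constant $C$ such that
$$|\Phi_\xi(\exp(Y+iY'))|\le C\exp(\lambda S(Y)+C|Y|+C|Y'|)\qquad(Y,Y'\in\fr b).$$
\end{proposition}

\begin{proof}
We use the coordinates $h_j=\beta_j(Y)$ on $\fr b_\bc$, and put $z_j=e^{h_j}$.

{\it Step 1: a convergent expansion.} By the theorem of Casselman and Osborne (\cite{CO}; \cite{W} Section 3.7), a finitely generated admissible $(\fr g,K)$-module is finitely generated over $U(\fr n_0)$. Choose such generators $\psi_1,\ldots,\psi_e$ for the module generated by $\phi$, the first $d$ being the components of $\Phi$. For $u\in U(\fr n_0)$, the value $(u\psi)_\xi(\exp Y)$ equals $\psi_\xi(\exp Y)$ times a polynomial in $z$. Hence the vector $\Psi=((\psi_i)_\xi(\exp Y))_i$ satisfies
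\begin{equation}\label{system}
\partial\Psi/\partial h_j=C_j(z)\Psi\qquad(j=1,\ldots,r)
\end{equation}
with polynomial matrices $C_j$. Solving \eqref{system} along rays from the origin, we see that $\Psi$ is an entire function of $h$.

Let $E$ be the span of the translates of $\Psi$ by $(2\pi i\bz)^r$. Its elements satisfy \eqref{system}, so $E$ is finite-dimensional. Their first $d$ components satisfy \eqref{radial}. Write the translation by $2\pi i$ in the variable $h_j$ as $e^{2\pi i\Lambda_j}$, with commuting operators $\Lambda_j$ on $E$, and put $h\Lambda=\sum h_j\Lambda_j$. For $\Psi'\in E$ define
$$V(h)\Psi'=\mbox{the first $d$ components of }(e^{-h\Lambda}\Psi')(h).$$
Then $V$ is periodic, so it is a holomorphic function of $z\in(\bc^\times)^r$.

Gronwall's inequality for \eqref{system} gives $\|V\|\le C\prod|z_j|^{-C}$ when $0<|z_j|\le1$. So the exponents in the Laurent series of $V$ are bounded below. After subtracting a large integer from each $\Lambda_j$, we may assume that
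$$V=\sum_{m_1,\ldots,m_r\ge1}V_mz^m.$$
This series converges on all of $\bc^r$, and $\Phi_\xi(\exp Y)=V(h)e^{h\Lambda}\Psi$.

Put $\mu=\sum m_j\beta_j\in\fr b^*$, and let $e_j$ be the $j$-th unit vector. The function $V(h)e^{h\Lambda}$ satisfies \eqref{radial}, in which $\|\xi\|^2=\sum|\xi_j|^2z_j^2$. Comparing coefficients, we get
\begin{equation}\label{rec}
(|\mu|^2-C|\mu|)\|V_m\|\le8\pi^2\sum_j|\xi_j|^2\|V_{m-2e_j}\|+C\sum_j\|V_{m-e_j}\|.
\end{equation}

{\it Step 2: a majorant.} Fix $\lambda'$ with $2\pi<\lambda'<\lambda$, and put
$$b_m=\|V_m\|\max_{Y\in\fr b}\exp(\mu(Y)-\lambda'S(Y)).$$
The maximum is attained, because all $m_j\ge1$ and $S\ge c\max z_j$ by Lemma 5.1 (ii). We claim that the $b_m$ are bounded.

If not, there are arbitrarily large $m$ such that $b_m>0$ and $b_m\ge b_{m'}$ whenever $\sum m'_j\le\sum m_j$. For such an $m$, let $Y$ be a point where the maximum is attained. At this point
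$$\|V_{m-e_j}\|\le z_j\|V_m\|,\qquad\|V_{m-2e_j}\|\le z_j^2\|V_m\|.$$
Also $S-\mu/\lambda'$ has a minimum at $Y$. So Lemma 4.1 (iii) gives $\sqrt2\|\xi\|\le|\mu|/\lambda'$ there. Substituting in \eqref{rec}, we obtain
$$|\mu|^2-C|\mu|\le8\pi^2\|\xi\|^2+C\|\xi\|\le(2\pi/\lambda')^2|\mu|^2+C|\mu|.$$
Since $\lambda'>2\pi$, this bounds $|\mu|$, a contradiction.

Put $\gamma=\lambda/\lambda'>1$. Apply the bound on $b_m$ at the point $Y+(\log\gamma)H_\Delta$, where $S$ takes the value $\gamma S(Y)$. We get
$$\|V_m\|e^{\mu(Y)}\le C\gamma^{-(m_1+\cdots+m_r)}e^{\lambda S(Y)}.$$
Summing over $m$ and estimating $e^{h\Lambda}$, we obtain the proposition.
\end{proof}

\noindent{\it Proof of Theorem 1.6}. (i) The function $S(\cdot,\xi|_{\fr n})$ is continuous and $\phi_\xi$ is real analytic and nonzero. So we may assume that $l$ is an interior point of $\omega$ and that $\phi_\xi(lk)\ne0$ for some $k\in K$. Since $\alpha(H)\le\kappa$ for all $\alpha\in\Delta$, we have $U(H,\kappa)\subset[N_0,N_0]$. Thus Lemma 3.1 applies to $f=\phi_\xi$ and $n=1$. With $F$ and $\tau$ as in that lemma, it remains to show that
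$$\tau\le\sigma,\qquad\mbox{where }\sigma=2\pi S(l,\xi|_{\fr n}).$$

By Proposition 5.2, $F$ is an entire function of $\log s$. Write $l\in(\exp Y)K$ and $x_j=|\xi_j|e^{\beta_j(Y)}$. Then
$$|s|^{-1}S(Y+\kappa^{-1}(\log|s|)H)=\cF\big((x_j|s|^{\beta_j(H)/\kappa-1})_j\big).$$
By upper semicontinuity and Lemma 5.1 (i), the upper limit of this expression as $|s|\to\infty$ is at most $S(l,\xi|_{\fr n})$. So for every $\ve>0$,
\begin{equation}\label{type}
|F(s)|\le C_\ve e^{(\sigma+\ve)|s|}\qquad(|s|\ge1,\ |\arg s|<\pi).
\end{equation}

Suppose that $\tau>\sigma$. Choose $\tau'\in(\sigma,\tau)$ and $\vartheta\in(\pi/2,\pi)$ with $\tau'|\cos\vartheta|>\sigma$. On the sector $|\arg s|\le\vartheta$ put
$$F_1(s)=e^{\tau's}F(s+1/\sin\vartheta).$$
By \eqref{type}, $F_1$ is of exponential type, and it decays exponentially on the rays $\arg s=\pm\vartheta$. It is bounded on the positive axis, because $\tau'<\tau$. Each half of the sector has opening less than $\pi$. So $F_1$ is bounded by the Phragm\'en--Lindel\"of theorem.

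Now $F_1(\zeta^{2\vartheta/\pi})$ is bounded for $\re\zeta\ge0$. On the imaginary axis the logarithm of its modulus is at most $C-c|\zeta|^{2\vartheta/\pi}$. Since $2\vartheta/\pi>1$, the Poisson integral of this bound is $-\infty$. Hence $F_1\equiv0$, which contradicts $F(1)\ne0$.

(ii) The lower bound is (i) with $J=\Delta$. For $n\in N_0$, $l\in\omega$ and $k\in K$ we have
$$R_\Delta(\phi,nl(\exp tH_\Delta)k)=e^tR_\Delta(\phi,l).$$
The second term in Theorem 1.4 is $O(\exp(-ce^{2t}))$. So that theorem gives the upper bound. \hfill$\square$

\section{Appendix}

Let $G=SL(n,\br)$ with $B(X,Y)={\rm tr}\,XY$. Then $\fr b=\fr a$ has the metric $\sum dt_i^2$. The computation below is the quadratic one among Givental's identities (\cite{Gi}).

\begin{lemma}
The functions defined by \eqref{defF} and \eqref{Giv} coincide.
\end{lemma}

\begin{proof}
The function \eqref{defF} is increasing and upper semicontinuous, so it is continuous under decreasing limits. We may therefore assume that all $y_j>0$.

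Suppose that a smooth function $w$ on $\fr a$ satisfies
\begin{equation}\label{eik}
|\nabla w|^2=2\sum y_j^2,\qquad c\max y_j\le w\le C\max y_j.
\end{equation}
Integration along any curve in \eqref{defF} shows that $w$ is at most the infimum. Along the unit speed curve of steepest descent of $w$ we have $w'\le-cw$. So this curve is admissible, and its cost is exactly $w$. Hence it is enough to check \eqref{eik} for the function $w$ given by \eqref{Giv}.

The sum in \eqref{Giv} is proper in the free variables and has positive definite Hessian. So $w$ is smooth. Put
$$u_{k,i}=e^{T_{k+1,i}-T_{k,i}},\qquad v_{k,i}=e^{T_{k,i}-T_{k+1,i+1}}\qquad(1\le i\le k\le n-1),$$
and let both be zero for other indices. Since $u_{n-1,j}v_{n-1,j}=y_j^2$, we have $w\ge\max y_j$. The choice $T_{k,i}=(T_{k+1,i}+T_{k+1,i+1})/2$ gives $w\le C\max y_j$.

Put $p_{k,i}=u_{k-1,i}-v_{k-1,i-1}$. At the minimum we have
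\begin{equation}\label{crit}
p_{k,i}=u_{k,i}-v_{k,i}\quad(k<n),\qquad\partial w/\partial t_i=p_{n,i},\qquad\sum_ip_{n,i}=0.
\end{equation}
Put $d_k=\sum_ip_{k,i}^2-2\sum_iu_{k-1,i}v_{k-1,i}$. Using \eqref{crit} and the identity $v_{k,i}u_{k,i+1}=u_{k-1,i}v_{k-1,i}$, we find
$$d_{k+1}=\sum_i(u_{k,i}-v_{k,i})^2-2\sum_iv_{k,i}u_{k,i+1}=d_k.$$
Since $d_1=0$, we get $d_n=0$. This is the equation in \eqref{eik}.
\end{proof}

We finish by checking the formulas of Example 1.8 (i). For $n=3$ put $\eta_j=y_j^{2/3}$ and $w=(\eta_1+\eta_2)^{3/2}$. Then
$$|\nabla w|^2=2(\eta_1+\eta_2)(\eta_1^2-\eta_1\eta_2+\eta_2^2)=2(y_1^2+y_2^2).$$
So $w$ satisfies \eqref{eik}, and $w=\cF$.

For general $n$, the numbers $u_{k,i}=k+1-i$ and $v_{k,i}=i$ satisfy $v_{k,i}u_{k,i+1}=u_{k-1,i}v_{k-1,i}$, so they come from an array $T_{k,i}$. They also satisfy the first equation of \eqref{crit}, and give $y_j^2=j(n-j)$. Hence at this point
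$$\cF(y)=\frac12\sum_{k=1}^{n-1}k(k+1)=\frac{n(n^2-1)}6.$$

\end{document}
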